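\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{times}
\usepackage[breaklinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\tv}{\mathrm{TV}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\ce}{\mathcal{E}}
\renewcommand{\tilde}{\widetilde}
\numberwithin{equation}{section}

\begin{document}

\title[Deterministic KPZ under weak noise]{Universality of deterministic KPZ under weak noise in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{KPZ equation, random surface, weak disorder, scaling limit, universality}

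\begin{abstract}
A surface over $\zz^d$, $d\ge 3$, is grown by applying a nonlinear rule to neighboring heights and then adding independent noise. The rule is smooth, strictly monotone, symmetric and equivariant under constant shifts. It need not be convex or linearizable by a Cole--Hopf transform. It is shown that if the strength of the noise is small but fixed, then the heights have bounded fluctuations. Moreover, under parabolic scaling the surface splits into a linear drift, a stationary random field, and a solution of the deterministic KPZ equation with renormalized coefficients.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main result}
Fix $d\ge 3$. Let $B:=\{\pm e_1,\ldots,\pm e_d\}\subset\zz^d$ and $A:=B\cup\{0\}$. Let $z=(z_{t,x})_{t\in\zz,x\in\zz^d}$ be i.i.d.~standard Gaussian random variables, and let $\zeta:\rr\to\rr$ have Lipschitz constant $\lambda$. Given $\phi:\rr^A\to\rr$, we study surfaces that grow according to
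\begin{equation}\label{evolve}
f(t+1,x)=\phi((f(t,x+a))_{a\in A})+\zeta(z_{t+1,x}).
\end{equation}
For instance, the noise may be Gaussian or uniform, and $\lambda$ measures its strength. We make four assumptions on $\phi$.
\begin{itemize}
\item {\it Equivariance.} Adding a constant to all coordinates of $u$ adds that constant to $\phi(u)$.
\item {\it Symmetry.} The function $\phi$ is unchanged by the action on $A$ of permutations and reflections of the coordinate axes.
\item {\it Strict monotonicity.} The derivatives $p_a:=\partial_a\phi$, $a\in A$, are positive.
\item {\it Regularity.} The function $\phi$ is $C^3$, and there is $\theta\ge1$ such that for all $a,b,c\in A$ with $a\ne b$,
\begin{equation}\label{reg}
|\partial_a\partial_b\phi|+|\partial_a\partial_b\partial_c\phi|\le\theta p_ap_b\quad\text{on }\rr^A.
\end{equation}
\end{itemize}
Condition \eqref{reg} holds whenever the $p_a$ are bounded away from zero and the second and third derivatives of $\phi$ are bounded. Put
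\[
\beta:=\partial_{e_1}\phi(0),\qquad \gamma:=\partial_{e_1}^2\phi(0)-\partial_{e_1}\partial_{-e_1}\phi(0).
\]
Let $g:\rr^d\to\rr$ be Lipschitz. For $\beta'>0$ and $\gamma'\in\rr$, the deterministic KPZ equation $\partial_t\Phi=\beta'\Delta\Phi+\gamma'|\nabla\Phi|^2$ with initial data $g$ has the solution
\begin{equation}\label{colehopf}
\Phi(t,x)=\frac{\beta'}{\gamma'}\log\ee\exp\Bigl(\frac{\gamma'}{\beta'}\,g\bigl(x+\sqrt{2\beta't}\,Z\bigr)\Bigr),
\end{equation}
where $Z$ is a standard Gaussian vector. For $\gamma'=0$ this is read as $\ee g(x+\sqrt{2\beta't}Z)$.

Let $f_\ve$ solve \eqref{evolve} with $f_\ve(0,x)=g(\ve x)$, and let $f^0$ solve it with $f^0(0,\cdot)=0$. Write $t_\ve:=[\ve^{-2}t]$ and $x_\ve:=[\ve^{-1}x]$, with integer parts taken coordinatewise. Chatterjee \cite{cha} proved that in the absence of noise, $f_\ve(t_\ve,x_\ve)-t_\ve\phi(0)$ converges to \eqref{colehopf} with coefficients $(\beta,\gamma)$. Our main result extends this to noise whose strength does not tend to zero with $\ve$.

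\begin{thm}\label{main}
There is $\lambda_0>0$, depending only on $d$ and $\phi$, with the following property. If $\lambda\le\lambda_0$, then there are real numbers $\beta_*>0$, $\gamma_*$, $v_*$, $c_*$ and a random field $\chi$ on $\zz\times\zz^d$, none of them depending on $g$, such that the following hold.
\begin{enumerate}
\item[(a)] The fluctuations are bounded: $\sup_t\ee e^{|f^0(t,0)-v_*t|}<\infty$. The field $\chi$ is centered and stationary in space and time, $\ee e^{|\chi(0,0)|}<\infty$, and $v_*t+\chi(t,x)$ solves \eqref{evolve} for all $t\in\zz$.
\item[(b)] Let $\Phi$ be given by \eqref{colehopf} with coefficients $(\beta_*,\gamma_*)$. For every compact $\mathcal K\subset(0,\infty)\times\rr^d$,
\[
\sup_{(t,x)\in\mathcal K}\bigl|f_\ve(t_\ve,x_\ve)-v_*t_\ve-c_*-\chi(t_\ve,x_\ve)-\Phi(t,x)\bigr|\to0
\]
in probability as $\ve\to0$.
\item[(c)] As $\lambda\to0$, $(\beta_*,\gamma_*)\to(\beta,\gamma)$ uniformly in $\zeta$. In particular, if $\gamma\neq0$, the limiting equation is nonlinear for all small $\lambda$.
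\end{enumerate}
\end{thm}

The field $\chi$ is removed by averaging over any growing number of sites.

\begin{cor}\label{avg}
Let $\lambda\le\lambda_0$, $r_\ve\to\infty$ and $\ve r_\ve\to0$. For $t>0$ and $x\in\rr^d$, the average of $f_\ve(t_\ve,y)-v_*t_\ve-c_*$ over $|y-x_\ve|\le r_\ve$ converges in probability to $\Phi(t,x)$.
\end{cor}

When $\lambda=0$, we have $\chi=0$, $c_*=0$ and $(\beta_*,\gamma_*)=(\beta,\gamma)$, and (b) becomes the conclusion of \cite{cha}. Our hypotheses are stronger than those of \cite{cha}, which allows every $d$ and asks only that $\phi$ be monotone and $C^2$ in place of our last two conditions. The restriction on $d$ cannot be dropped, since for linear $\phi$ and Gaussian noise the variance of $f^0(t,0)$ diverges when $d\le2$. We do not obtain a useful value of $\lambda_0$, and we do not identify the fluctuations around $\Phi$.

\subsection{Examples}
The assumptions hold for
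\[
\phi(u)=u_0+\frac1{2d}\sum_{b\in B}V(u_b-u_0)
\]
if $V$ is $C^3$, $V'$ takes values in a compact subset of $(0,1)$, and $V''$ and $V'''$ are bounded. Here $\beta=V'(0)/2d$ and $\gamma=V''(0)/2d$, and $V$ need not be convex. They also hold for the lattice version of the lateral growth mechanism of Kardar, Parisi and Zhang \cite{kpz},
\[
\phi(u)=u_0+\beta\sum_{b\in B}(u_b-u_0)+2\gamma\Bigl(1+\frac14\sum_{i=1}^d(u_{e_i}-u_{-e_i})^2\Bigr)^{1/2},
\]
provided that $|\gamma|<\beta<1/2d$. Finally, they hold for $\phi(u)=\vartheta^{-1}\log\sum_{a\in A}e^{\vartheta u_a}$, $\vartheta\ne0$, which gives the directed polymer built on a lazy walk. In this last example the recursion is linear in $e^{\vartheta f}$.

\subsection{Literature on KPZ in high dimensions}
The deterministic theorem of \cite{cha} was extended by Chatterjee and Souganidis \cite{cs} to less symmetric rules, and to nonsmooth rules, for which other equations appear in the limit. For general rules with noise, Chatterjee \cite{super} proved the variance bound $O(t)$, and $O(t/\log t)$ for several models, and he established a local form of KPZ growth as the noise vanishes \cite{local}. In dimension one, the stochastic KPZ equation arises from general rules with vanishing noise \cite{ac}; see also \cite{llwz}.

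For $d\ge3$, it has been expected since \cite{kpz} that weak noise produces a smooth phase; see the survey \cite{ton}. This is well understood for directed polymers \cite{is,bol,lz}, and for the KPZ equation with quadratic nonlinearity and mollified noise \cite{mu,dgrz,ccm}. These works all rely on the Cole--Hopf transform. A different line of work treats Burgers-type equations with an explicit invariant measure \cite{cgt,ckm}. Unterberger \cite{unt} obtained estimates on a single scale for convex nonquadratic nonlinearities.

The closest earlier result is that of Chatterjee \cite{poly}, who proved Corollary \ref{avg}, with convergence in $L^2$, for the nearest-neighbor directed polymer throughout its $L^2$ regime. He asked there whether other growth models behave in the same way. Theorem \ref{main} answers this for all rules in our class at small noise. To our knowledge, even the bound on fluctuations in part (a) is new for nonlinear rules that do not reduce to polymers.

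The proof borrows several tools. The backward random walk comes from \cite{super}. Exponentiating to obtain a linear subsolution is a classical device; see \cite{unt}. Lemma \ref{response}(i) is a discrete form of the reverse H\"older inequality for BMO martingales \cite{kaz}. Gaussian concentration around a set of good environments was applied to polymers by Carmona and Hu \cite{ch}. Induction on scales for walks in random environments goes back to \cite{bk,sz}, and our last step is a comparison argument of Barles--Souganidis type \cite{bs}. The main new ingredient is Lemma \ref{stability}, together with its use in closing the induction.

\section{Proof of the main result}
Throughout, $C$ denotes a positive constant that depends only on $d$ and $\phi$ and may change from one occurrence to the next. Thresholds implicit in the word `large' depend only on $d$ and $\phi$ as well. We assume that $\lambda\le1$ and $\phi(0)=\zeta(0)=0$, since subtracting constants from $\phi$ and $\zeta$ changes only $v_*$. We write $|x|$ and $|x|_1$ for the Euclidean and $\ell^1$ norms, $\|\psi\|$ for the supremum norm, and $\|\cdot\|_\tv$ for half the $\ell^1$ norm.

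\subsection{A random walk representation of the response}
The \emph{forcing} of a surface $F$ at $(t,x)$ is $F(t,x)-\phi((F(t-1,x+a))_{a\in A})$. If two surfaces have the same forcing during $(t-n,t]$, then by monotonicity and equivariance their difference $D$ satisfies
\begin{equation}\label{maxp}
\min_{|y-x|_1\le n}D(t-n,y)\le D(t,x)\le\max_{|y-x|_1\le n}D(t-n,y).
\end{equation}
By equivariance, $\sum_ap_a=1$. The \emph{walk of $F$} runs backwards in time, stepping from $(t,x)$ to $(t-1,x+a)$ with probability $p_a((F(t-1,x+b))_{b\in A})$. We write $P_{t,x}$ and $E_{t,x}$ for its law and expectation when started at $(t,x)$, and reserve $\pp$ and $\ee$ for the noise. Let $S_k$ be its position after $k$ steps, and put
\[
Y_k:=S_k-S_0,\qquad G_{t,n}(x,y):=P_{t,x}(S_n=y),\qquad G_{t,n}\psi(x):=E_{t,x}\psi(S_n).
\]
For $u,v\in\rr^A$, let $\var_u(v)$ be the variance of $v$ under the weights $p_a(u)$.

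\begin{lmm}\label{onestep}
We have $|\nabla^2\phi(u)[v,v']|\le\theta\sqrt{\var_u(v)\var_u(v')}$, and for either sign,
\[
e^{\pm\theta(\phi(u+v)-\phi(u))}\le\sum_{a\in A}p_a(u)e^{\pm\theta v_a}.
\]
\end{lmm}
\begin{proof}
The rows of $\nabla^2\phi$ sum to zero, so
\begin{equation}\label{hess}
\nabla^2\phi[v,v']=-\frac12\sum_{a\ne b}\partial_a\partial_b\phi\,(v_a-v_b)(v'_a-v'_b).
\end{equation}
Since $\var_u(v)=\frac12\sum_{a,b}p_ap_b(v_a-v_b)^2$, the first claim follows from \eqref{reg}. Now let $\tau=\pm\theta$, and define $\Psi$ on $(0,\infty)^A$ by $\Psi(e^{\tau u})=e^{\tau\phi(u)}$. Its second derivative at $e^{\tau u}$ in the direction $(e^{\tau u_a}y_a)_{a\in A}$ equals
\[
\Psi\cdot\bigl(\tau^{-1}\nabla^2\phi(u)[y,y]-\var_u(y)\bigr)\le0.
\]
So $\Psi$ is concave. The second claim says that it lies below its tangent plane.
\end{proof}

Given $t$, $n$ and $\psi:\zz^d\to\rr$, let $F^\psi$ be the surface that equals $F$ before time $t-n$, equals $F+\psi$ at time $t-n$, and has the same forcing as $F$ afterwards. Define the \emph{response}
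\[
N_{t,n}\psi:=F^\psi(t,\cdot)-F(t,\cdot).
\]
Dropping subscripts, iteration of Lemma \ref{onestep} gives
\begin{equation}\label{expo}
e^{\pm\theta N\psi}\le Ge^{\pm\theta\psi}.
\end{equation}
Hoeffding's lemma then gives
\begin{equation}\label{quad}
|N\psi-G\psi|\le\theta\|\psi\|^2.
\end{equation}
When these are evaluated at $x$, only the values of $\psi$ within $\ell^1$ distance $n$ of $x$ matter.

Suppose that $\tilde F$ has the same forcing as $F$ during $(t-n,t]$, and that $\tilde F-F=D+\text{const}$ at time $t-n$, where $|D|\le\omega$ within $\ell^1$ distance $n$ of $x$. Then the response of $\tilde F$ is $\tilde N\psi=N(D+\psi)-ND$. Using \eqref{maxp}, and \eqref{quad} with $\|\psi\|\le\omega$, we get
\begin{equation}\label{transfer}
|\tilde N\psi(x)-N\psi(x)|\le2\omega\ \text{ for all }\psi,\qquad\|\tilde G(x,\cdot)-G(x,\cdot)\|_\tv\le C\omega.
\end{equation}

We will also use Khasminskii's inequality. If $J\ge0$ is a function on space-time and $E_{t,x}\sum_kJ(t-k,S_k)\le c<1$ for all starting points that the walk can reach, then
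\begin{equation}\label{khas}
E_{t,x}\prod_k\bigl(1+J(t-k,S_k)\bigr)\le(1-c)^{-1}.
\end{equation}
To see this, expand the product and apply the Markov property.

\begin{lmm}\label{response}
There is $\omega_0\in(0,1)$, depending only on $d$ and $\phi$, such that the following hold whenever $\|\psi\|\le\omega\le\omega_0$.
\begin{enumerate}
\item[(i)] From any starting point, the law $P^\psi$ of the walk of $F^\psi$ satisfies $P^\psi(\Gamma)\le2P(\Gamma)^{9/10}$ for every event $\Gamma$.
\item[(ii)] There is a symmetric bilinear form $Q=Q_{t,n,x}$, determined by $F$, with $|Q[\psi_1,\psi_2]|^2\le\theta^2\,G(\psi_1^2)(x)\,G(\psi_2^2)(x)$ and
\[
\bigl|N\psi(x)-G\psi(x)-\tfrac12Q[\psi,\psi]\bigr|\le C\omega^3.
\]
\end{enumerate}
\end{lmm}
\begin{proof}
Take $u,v\in\rr^A$ with $\|v\|\le\omega$. By \eqref{reg},
\[
\Bigl|\frac d{d\tau}\log p_a(u+\tau v)\Bigr|\le\theta\sum_bp_b(u+\tau v)|v_b-v_a|\le2\theta\omega.
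\]
So if $\omega_0$ is small, then $p_a(u+\tau v)/p_a(u)\in[1/2,2]$ for $\tau\in[0,1]$. Moreover, the ratios $\pi_a:=p_a(u+v)/p_a(u)$ satisfy $\sum_ap_a(u)(\pi_a-1)^2\le C\var_u(v)$. Since $\sum_ap_a(u)\pi_a=1$, it follows that
\begin{equation}\label{ratio}
\sum_ap_a(u)\pi_a^{20}\le1+C\var_u(v).
\end{equation}
By \eqref{hess} and \eqref{reg}, we also have
\begin{equation}\label{taylor}
\phi(u+v)-\phi(u)=p(u)\cdot v+\tfrac12\nabla^2\phi(u)[v,v]+O(\omega\var_u(v)).
\end{equation}

Let $s=t-n$, and start the walk of $F$ at some time $t'\ge s$. For a function $y$ on space-time, let $y_k\in\rr^A$ list the values $y(t'-k-1,S_k+a)$. Put
\[
\ce(y):=E\sum_{k<t'-s}\var_{F_k}(y_k).
\]
Write $y(t'-k,S_k)=p(F_k)\cdot y_k+\varrho_k$. The conditional expected increment of $y^2$ in one step of the walk is at least $\var_{F_k}(y_k)-2\|y\||\varrho_k|$. Summing over $k$ gives
\begin{equation}\label{energy}
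\ce(y)\le\|y\|^2+2\|y\|\,E\sum_k|\varrho_k|.
\end{equation}
Now let $v:=F^\psi-F$, so that $\|v\|\le\omega$. For $y=v$, \eqref{taylor} gives $|\varrho_k|\le C\var_{F_k}(v_k)$. Hence $\ce(v)\le2\omega^2$ if $\omega_0$ is small.

The density $\Pi$ of $P^\psi$ with respect to $P$ is the product of the ratios $\pi_a$ along the path. Let $\Pi':=\prod_k(1+C\var_{F_k}(v_k))$. Then $E(\Pi^{20}/\Pi')\le1$ by \eqref{ratio}, and $E\Pi'\le4$ by \eqref{khas}. Thus $E\Pi^{10}\le2$, and (i) follows from H\"older's inequality.

For (ii), let $\hat\psi(t',\cdot):=G_{t',t'-s}\psi$, and define
\[
Q[\psi_1,\psi_2]:=E_{t,x}\sum_{k<n}\nabla^2\phi(F_k)[(\hat\psi_1)_k,(\hat\psi_2)_k].
\]
Along the walk $\hat\psi$ is a martingale, so $\ce(\hat\psi)\le G(\psi^2)(x)$. With Lemma \ref{onestep}, this gives the bound on $Q$. The function $v-\hat\psi$ is $O(\omega^2)$ by \eqref{quad}, and it has the same residuals $\varrho_k$ as $v$. So $\ce(v-\hat\psi)\le C\omega^4$ by \eqref{energy}. Summing \eqref{taylor} along the walk gives
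\[
N\psi(x)-G\psi(x)=\frac12E_{t,x}\sum_{k<n}\nabla^2\phi(F_k)[v_k,v_k]+O(\omega^3).
\]
Replacing $v$ by $\hat\psi$ in the sum costs at most $\theta\sqrt{\ce(v-\hat\psi)\ce(v+\hat\psi)}\le C\omega^3$.
\end{proof}

\subsection{Plan of the proof}
We prove by induction on the time horizon $T$ that the heights have exponential tails, that they forget the distant past, and that the walk is diffusive. Diffusivity on smaller scales shows that in a typical environment, the walk is spread out on scale $T$. The difficulty is to improve `typical' to an event whose probability is high enough for the next step.

By Gaussian concentration, all but very few environments lie within distance $T^{1/1000}$ of a typical one. A perturbation of this size is tiny outside a sparse set of points. In three or more dimensions, the walk hardly feels the tiny part and rarely hits the sparse set. By Lemma \ref{onestep}, the effect of the perturbation on the heights is therefore strongly damped. This yields both the tail bound and the concentration of the response on scale $T$. When the induction is complete, the expansion in Lemma \ref{response}(ii) identifies the limit.

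\subsection{The induction hypothesis}
Fix the exponents
\[
\kappa=10^{-3},\quad\alpha=\kappa/4,\quad\delta=\alpha/4,\quad\sigma=\delta/100,\quad\eta=\sigma/100,\quad\rho=10^{-5},
\]
and let
\[
M=10^7d,\qquad q=8\theta(2M+d+3)/\kappa,\qquad q_n=q(1+n^{-\kappa}).
\]
For $s\in\zz$, let $f^s$ solve \eqref{evolve} with $f^s(s,\cdot)=0$. Put
\[
\mu(n):=\ee f^0(n,0),\qquad h^s(t,x):=f^s(t,x)-\mu(t-s).
\]
The law of $h^s(t,x)$ depends only on $t-s$. Let $R_m:=m^{1/2+2\eta}$. When $m$ is understood, write $\bar y:=y1_{\{|y|\le R_m\}}$. Using the walk of $f^0$, define
\[
\beta_m:=\frac1{2m}\ee E_{2m,0}\bigl[(\bar Y_m\cdot e_1)^2\bigr].
\]
For $t\ge m$, call the triple $(t,x,m)$ \emph{$K$-good} if the walk of $f^0$ satisfies the following conditions.
\begin{enumerate}
\item[(G1)] $P_{t,x}(|Y_m|>m^{1/2+\eta})\le Km^{-\eta}$.
\item[(G2)] $\|G_{t,m}(x,\cdot)-G_{t,m}(x',\cdot)\|_\tv\le Km^{-\sigma}$ whenever $|x-x'|\le m^{1/2-2\sigma}$.
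\item[(G3)] If $t\ge2m$, then all entries of
\[
R_m^{-1}E_{t,x}\bar Y_m\quad\text{and}\quad R_m^{-2}\bigl(E_{t,x}[\bar Y_m\otimes\bar Y_m]-2m\beta_mI\bigr)
\]
have absolute value at most $Km^{-\alpha}$.
\end{enumerate}
Goodness for $f^s$ is defined by shifting time.

\begin{prop}\label{induction}
There are $m_0$ and $\lambda_0>0$ such that for $\lambda\le\lambda_0$ and all $T\ge1$:
\begin{enumerate}
\item[(I)] $\ee e^{q_T|h^0(T,0)|}\le4-T^{-\alpha/2}$.
\item[(II)] If $0\le s\le T/2$, then $\pp(|h^0(T,0)-h^s(T,0)|>T^{-\alpha})\le T^{-M}$.
\item[(III)] If $m\ge m_0$ and $T/2\le m\le T$, then $(T,0,m)$ is $1$-good with probability at least $1-T^{-M}$.
\item[(IV)] If $T=2m$ and $m\ge m_0$, then $|\beta_m-\beta|\le\beta/2-m^{-\delta/10}$.
\end{enumerate}
\end{prop}

We begin with the base case. When $\lambda=0$, the heights vanish and the walk is a lazy simple random walk with covariance $2\beta I$ per step. In this case $\beta_m\to\beta$, the probability in (G1) is at most $m^{-2\eta}$, and the quantities in (G3) vanish. The distance in (G2) is at most $C|x-x'|/\sqrt m$, by the standard gradient estimate for aperiodic walks \cite[Chapter 2]{ll}. Choose $m_0$ so that for $\lambda=0$ and $m\ge m_0$, (G1)--(G3) with $K=1$ and (IV) all hold strictly.

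For fixed $T$, the quantities in the proposition depend continuously on finitely many of the variables $\zeta(z_{t,x})$, and $|\zeta(z_{t,x})|\le\lambda|z_{t,x}|$. So for any $T_0$ there is $\lambda_0>0$ such that (I)--(IV) hold for all $T\le T_0$. Smallness of $\lambda$ is used only here.

From now until the end of Subsection \ref{stepsec}, we assume that $T$ is large and that (I)--(IV) hold at all times less than $T$. Let
\[
r:=T^\kappa,\qquad L:=\theta^{-1}\log r,\qquad\cc:=\{(t,x):0\le t\le T,\ |x|_1\le2T-t\}.
\]
A walk started in $\cc$ stays in $\cc$. For $t<T$, define
\[
H_t:=\max\{|h^s(t',x)|:0\le s\le t'\le t,\ (t',x)\in\cc\}.
\]
This depends only on the noise up to time $t$. Since $q_n$ is decreasing, (I) gives
\begin{equation}\label{Hbound}
\ee e^{q_tH_t}\le T^{d+3},\qquad\ee H_t\le\frac{d+3}q\log T,\qquad\pp(H_{T-1}>L/8)\le T^{-2M}.
\end{equation}
By \eqref{maxp}, $|f^0(T,0)-f^t(T,0)-\mu(t)|\le\max_{|x|_1\le T-t}|h^0(t,x)|$. Taking expectations shows that $|\mu(T)-\mu(T-t)-\mu(t)|\le\ee H_t$. Hence
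\begin{equation}\label{split}
|h^0(T,0)|\le\max_{|x|_1\le T-t}|h^0(t,x)|+|h^t(T,0)|+\frac{d+3}q\log T.
\end{equation}

\begin{lmm}\label{memory}
Let $0\le s<t<T$ and $n=t-s$. Then
\begin{equation}\label{tele}
\pp(|h^0(t,x)-h^s(t,x)|>Cn^{-\alpha})\le2n^{-M}.
\end{equation}
If moreover $n\ge T/4$, then
\begin{equation}\label{center}
|\mu(T)-\mu(T-s)-\mu(t)+\mu(t-s)|\le CT^{-\alpha}.
\end{equation}
Finally, there is $K$, depending only on $d$ and $\phi$, such that each triple $(t,x,m)$ with $m_0\le m\le T/3$ and $m\le t\le T$ is $K$-good with probability at least $1-Cm^{d-M}$.
\end{lmm}
\begin{proof}
For \eqref{tele}, use (II) to compare successively the surfaces started at times $t-n$, $t-2n$, $t-4n,\ldots$, and finally $0$. By \eqref{maxp}, the left side of \eqref{center} is at most $\ee\max_{|x|_1\le T}|h^0(t,x)-h^s(t,x)|$. This is at most $CT^{-\alpha}$ by \eqref{tele}, a union bound, and the moment bound (I).

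The last claim follows from (III) if $t\le2m$. If $t>2m$, then (III) applies to $f^{t-2m}$. By \eqref{tele}, except with probability $Cm^{d-M}$, the difference $f^0-f^{t-2m}$ at time $t-m$ is within $Cm^{-\alpha}$ of a constant on the set $|y-x|_1\le(d+1)m$. Now apply \eqref{transfer}.
\end{proof}

\subsection{Random walk transition probabilities}
This subsection is deterministic. A quantity is called \emph{negligible} if it is at most $\exp(-T^{1/C})$ for large $T$.

\begin{prop}\label{walk}
Suppose that $\beta/2\le\beta_m\le2\beta$ and that $(t,x,m)$ is $K$-good whenever $T^\rho\le m\le T/3$, $m\le t\le T$ and $|x|\le T^2$. If $T$ is large, then the following hold for $T^{16\kappa}\le n\le T$, $t\le T$ and $|x|\le2T$, with $t\ge n$ in {\rm(b)--(d)}.
\begin{enumerate}
\item[(a)] $P_{t,x}(|Y_k|>u)\le C\exp(-u/(Cn^{1/2+\eta}))$ for $k\le\min\{n,t\}$ and $u>0$.
\item[(b)] $G_{t,n}(x,y)\le n^{-7/5}$ for all $y$.
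\item[(c)] The distance $\|G_{t,n}(x,\cdot)-G_{t,n}(x',\cdot)\|_\tv$ is at most $n^{-1/30}$ if $|x-x'|\le n^{1/3}$, and at most $n^{-3\sigma/2}$ if $|x-x'|\le n^{1/2-2\sigma}$.
\item[(d)] If $n^{1-\delta}\le m\le n^{1-\delta/2}$, then $E_{t,x}[Y_n\otimes Y_n]=2n\beta_mI+O(n^{1-\delta/5})$.
\end{enumerate}
The same holds with the range $t\le T$ replaced throughout by $t\le T'$, for any $T'\le T$.
\end{prop}
\begin{proof}
The argument below involves only sites within distance $CT$ of $x$. We may therefore treat the hypothesis as valid at all sites.

{\it Step 1: Tails.} We prove (a) for all $n\ge T^{2\rho}$. Let $R=n^{1/2+\eta}$. For $k\le n/3$, we have $P(|Y_k|>R)\le1/4$ from every starting point. This is trivial if $k\le\sqrt n$, and follows from (G1) otherwise. Stopping the walk when $|Y_j|$ first exceeds $2R$ gives
\[
\tfrac34P\bigl(\max_{j\le k}|Y_j|>2R\bigr)\le P(|Y_k|>R)\le\tfrac14.
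\]
By the strong Markov property, $P(|Y_k|>i(2R+1))\le3^{-i}$ for all integers $i\ge1$. A duration $k\le n$ splits into four such pieces, and (a) follows. In particular, if $m\ge T^{2\rho}$, the probability of moving farther than $R_m$ in a given number $k\le2m$ of steps is negligible.

{\it Step 2: Gaussian approximation.} Let $n\ge T^{3\rho}$ and $n^{1-\delta}\le m\le n^{1-\delta/2}$. Divide the $n$ steps into $J=[n/m]-1$ blocks of length $m$, followed by a remainder of length less than $2m$. Each block starts at a time at least $2m$, so (G3) applies to it.

Let $\xi_1,\ldots,\xi_J$ be the displacements in the blocks. Up to negligible errors, we may replace $\xi_i$ by $\bar\xi_i$ and bound the displacement in the remainder by $R_m$. By (G3) and the Markov property,
\[
E\Bigl[\sum_{i,j}\bar\xi_i\otimes\bar\xi_j\Bigr]=2Jm\beta_mI+O(J^2R_m^2m^{-\alpha}).
\]
The error is $O(n^{1-2\delta})$. The remainder contributes $O(\sqrt nR_m)=O(n^{1-\delta/5})$ to $E[Y_n\otimes Y_n]$. This proves (d).

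Now take $m=\lceil n^{1-\delta}\rceil$ and $\ell=n^{1/2-\delta/10}$. Let $\psi:\rr^d\to\rr$ satisfy $\|\nabla^j\psi\|\le C\ell^{-j}$ for $0\le j\le3$. By Taylor expansion and (G3), one block acts on $\psi$ like convolution with the centered Gaussian law of covariance $2m\beta_mI$, up to an error $C(m^{-\alpha}+(R_m/\ell)^3)$. Convolution preserves the bounds on $\psi$. The remainder changes $\psi$ by $O(R_m/\ell)$. Since $J\le n^\delta$ and $R_m/\ell\le Cn^{-2\delta/5+2\eta}$, adding the errors gives
\begin{equation}\label{clt}
\|G_{t,n}\psi-\mathcal H\psi\|\le n^{-\delta/6},
\end{equation}
where $\mathcal H$ is convolution with a centered Gaussian law whose covariance is comparable to $nI$.

{\it Step 3: Delocalization.} Fix $s=t-n$ and $y$. Put $u_k(x):=G_{s+k,k}(x,y)$. For $n^{1/100}\le k\le n$, let $k'=\lceil k^{1-\delta/10}\rceil$. Choose a smooth $\psi$ with values in $[0,1]$ that equals $1$ within distance $R_{k'}$ of $y$, vanishes beyond distance $2R_{k'}$, and has $\|\nabla^j\psi\|\le CR_{k'}^{-j}$ for $j\le3$. By Step 1, $u_{k'}\le\|u_{k'}\|\psi$ up to a negligible error. Apply \eqref{clt} to the $k-k'$ steps from time $s+k$ to time $s+k'$. Up to a negligible error,
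\[
\|u_k\|\le C\bigl((R_{k'}/\sqrt k)^d+k^{-\delta/6}\bigr)\|u_{k'}\|\le(k'/k)^{1.45}\|u_{k'}\|,
\]
where the second inequality uses $d\ge3$. Start from $k=n$ and iterate until $k<n^{1/100}$, which takes a bounded number of steps. We get $\|u_n\|\le n^{-1.43}$, proving (b).

{\it Step 4: Mixing.} Let $\Omega(k,D)$ be the supremum of $\|G_{t,k}(x,\cdot)-G_{t,k}(x',\cdot)\|_\tv$ over $t\ge k$ and $|x-x'|\le D$. It is nonincreasing in $k$. Couple two walks maximally over their first $k$ steps, and again over the next $k'$ steps if they have not met. By Step 1,
\[
\Omega(k+k',D)\le\Omega(k,D)\,\Omega(k',D+2R_k)+\text{negligible}.
\]
Let $k_j=\lceil n^{\iota+5\sigma j}\rceil$ for $0\le j\le J$, where $\iota\ge0.7$ and $\iota+5\sigma J\le1-5\sigma$. For large $n$ we have $3R_{k_j}\le k_{j+1}^{1/2-2\sigma}$. So (G2) gives
\[
\Omega\bigl(k_0+\cdots+k_J,\,k_0^{1/2-2\sigma}\bigr)\le C\prod_{j=0}^Jk_j^{-\sigma}.
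\]
With $\iota=0.7$ and $J=[1/(20\sigma)]$, the right side is at most $Cn^{-0.035}$. This proves the first half of (c).

With $\iota=1-10\sigma$ and $J=1$, we get $\Omega([n/2],n^{1/2-7\sigma})\le n^{-1.9\sigma}$. Let $n'=\lceil n/2\rceil$ and $\|\psi_0\|\le1$. Then $G_{t-n',n-n'}\psi_0$ is within $2n^{-1.9\sigma}$ of its mollification $\psi$ on scale $n^{1/2-8\sigma}$. Since $8\sigma<\delta/10$, we can apply \eqref{clt} to $\psi$ over $n'$ steps. This gives
\[
|G_{t,n}\psi_0(x)-G_{t,n}\psi_0(x')|\le C\bigl(n^{-1.9\sigma}+n^{-\delta/6}+|x-x'|/\sqrt n\bigr),
\]
which proves the second half of (c).
\end{proof}

\subsection{Stability of typical environments}
Call a noise configuration $z$ \emph{typical} if it has the following properties.
\begin{enumerate}
\item[(T1)] $H_{T-1}\le L/8$.
\item[(T2)] For each $0\le s<T$, the walk of $f^s$ satisfies the conclusions of Proposition \ref{walk}, with time counted from $s$, at all starting points in $\cc$.
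\item[(T3)] $|h^0(t,x)-h^s(t,x)|\le CT^{-\alpha}$ whenever $(t,x)\in\cc$, $0\le s<t<T$ and $t-s\ge T/4$.
\end{enumerate}
Since $\rho M=100d$, a union bound using \eqref{Hbound}, Lemma \ref{memory} and (IV) shows that
\begin{equation}\label{typ}
\pp(z\text{ is typical})\ge1-T^{-10}.
\end{equation}
All the events that we consider depend on a fixed finite set of noise variables. Let $\|\cdot\|_2$ be the Euclidean norm on these variables. We use the Gaussian concentration inequality in the following form \cite{maurey}: for every Borel set $\Gamma$,
\begin{equation}\label{iso}
\pp(\operatorname{dist}(z,\Gamma)\ge r)\le e^{-r^2/4}/\pp(\Gamma).
\end{equation}

Call a surface \emph{admissible} if it is either $f^s$ with $0\le s\le T/2$, or $(f^0)^\psi$ where $\|\psi\|\le\omega_0$ and $\psi$ is added at a time in $[0,T/2]$. A tilde indicates that an object is built from a second noise configuration $\tilde z$.

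\begin{lmm}\label{stability}
Let $z$ be typical and $\|\tilde z-z\|_2\le r$. There is a time $\tau\in[T-T^{1/12},T-1]$ such that for every admissible $F$ and every $(\tau,x)\in\cc$,
\[
e^{\theta|\tilde F(\tau,x)-F(\tau,x)|}\le1+Cr^{-1}+Cr^{-6}e^{\theta\tilde H_\tau}.
\]
\end{lmm}
\begin{proof}
The forcings of $\tilde F$ and $F$ differ by $w:=\zeta(\tilde z)-\zeta(z)$, and $\|w\|_2\le r$. The set $\Sigma:=\{(t,x)\in\cc:|w(t,x)|>r^{-17}\}$ has at most $r^{36}$ points. By the pigeonhole principle, there is $\tau\in[T-T^{1/12},T-1]$ such that no point of $\Sigma$ has its time coordinate in $(\tau-r^{40},\tau]$.

By (T2) and Lemma \ref{response}(i), the walk of $F$ satisfies $P(S_k=y)\le k^{-5/4}$ for all $k\ge r^{16}$, from every starting point in $\cc$. Consequently, the walk started at $(\tau,x)$ hits $\Sigma$ with probability at most $r^{36}r^{-50}=r^{-14}$.

Let $U$ be the sum of $|w|1_{\Sigma^c}$ along the walk. We use $|w|\le r^{-17}$ for the first $r^{16}$ steps and the Cauchy--Schwarz inequality for the rest. From every starting point in $\cc$, this gives
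\[
EU\le Cr^{-1}+r\Bigl(\sum_{k\ge r^{16}}k^{-5/4}\Bigr)^{1/2}\le Cr^{-1}.
\]
So $Ee^{2\theta U}\le1+Cr^{-1}$ by \eqref{khas}.

Let $v:=\tilde F-F$. By Lemma \ref{onestep}, for either sign,
\[
e^{\pm\theta v(t,y)}\le e^{\theta|w(t,y)|}E_{t,y}e^{\pm\theta v(t-1,S_1)}.
\]
Iterate this from $(\tau,x)$, stopping when the walk hits $\Sigma$ or reaches the initial time of $F$. In the second case $v=0$. In the first case $|v|\le\tilde H_\tau+L/8+2$, by (T1) and \eqref{maxp}. By the Cauchy--Schwarz inequality,
\[
e^{\pm\theta v(\tau,x)}\le Ee^{\theta U}+Cr^{1/8}e^{\theta\tilde H_\tau}(Ee^{2\theta U})^{1/2}r^{-7}.
\]
This proves the lemma.
\end{proof}

Call $(z,\tilde z)$ a \emph{close pair} if $z$ is typical, $\|\tilde z-z\|_2\le r$, and $\tilde H_{T-1}\le L$. The next lemma carries the estimate from time $\tau$ to time $T$. It concerns differences of surfaces, because the heights themselves are sensitive to the most recent noise.

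\begin{lmm}\label{insens}
Let $(z,\tilde z)$ be a close pair, let $F$ be admissible, and put $D:=F-f^0$. Suppose that at time $t_0=\lceil3T/4\rceil$, $D$ is within $\omega\le1$ of a constant on $\cc$. Then for $|x|_1\le T/2$,
\[
|\tilde D(T,x)-D(T,x)|\le C(r^{-1}+\omega^4).
\]
\end{lmm}
\begin{proof}
By Lemma \ref{stability}, $|\tilde D-D|\le C/r$ on $\cc$ at time $\tau$. In view of \eqref{maxp}, it remains to bound the oscillation of $D(\tau,\cdot)$ on $\Lambda:=\{y:|y-x|_1\le T-\tau\}$.

Let $k=\lceil T^{0.3}\rceil$. Apply \eqref{quad} and the first half of Proposition \ref{walk}(c) between the times $t_0$ and $\tau-k$. Since $4k\le(T/5)^{1/3}$, the oscillation of $D(\tau-k,\cdot)$ on $\{y:|y-x|_1\le2k\}$ is at most $\omega':=C(T^{-1/30}+\omega^2)$. Now apply the same two facts between the times $\tau-k$ and $\tau$. Since $2T^{1/12}\le k^{1/3}$, the oscillation of $D(\tau,\cdot)$ on $\Lambda$ is at most $C(k^{-1/30}+\omega'^2)\le C(r^{-1}+\omega^4)$.
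\end{proof}

\begin{lmm}\label{conc}
Let $W$ be a function of the noise with $\ee W^2\le C$. Suppose that $|W(\tilde z)-W(z)|\le\Delta$ for every close pair. Then
\[
\pp(|W-\ee W|>2\Delta+T^{-1})\le2T^{-2M}.
\]
\end{lmm}
\begin{proof}
Let $w_0$ be a median of $W$. The set of typical $z$ with $W\ge w_0$ has probability at least $1/3$, and so does the set of typical $z$ with $W\le w_0$. By \eqref{iso} and \eqref{Hbound}, except with probability $2T^{-2M}$, a random $\tilde z$ forms a close pair with a point of each set. Then $|W(\tilde z)-w_0|\le\Delta$. The bound on $\ee W^2$ now gives $|\ee W-w_0|\le\Delta+T^{-1}$.
\end{proof}

\subsection{The induction step}\label{stepsec}
We now prove (I)--(IV) at time $T$.

{\it Proof of {\rm(I)}.} Let $s=[T/2]$, and let $\tilde z$ denote the actual noise. We split $\ee e^{q_T|\tilde h^0(T,0)|}$ according to three cases.

In the first case, no typical $z$ lies within distance $r$ of $\tilde z$. By \eqref{iso}, this has probability at most $2e^{-r^2/4}$. Let $q':=q_{T-s}$. By \eqref{split} with $t=s$, independence, \eqref{Hbound} and (I), we have $\ee e^{q'|\tilde h^0(T,0)|}\le T^C$. Since $1-q_T/q'\ge1/(Cr)$, H\"older's inequality bounds the contribution of this case by $T^Ce^{-r/C}\le1/T$.

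In the other two cases, choose a typical $z$ within distance $r$, and let $\tau$ be given by Lemma \ref{stability}. The second case is that $\tilde H_\tau\le L$. Then Lemma \ref{stability} and (T3) give $|\tilde h^0-\tilde h^s|\le CT^{-\alpha}$ on $\cc$ at time $\tau$. By \eqref{maxp} and \eqref{center},
\[
|\tilde h^0(T,0)-\tilde h^s(T,0)|\le CT^{-\alpha}.
\]
So this case contributes at most $e^{CT^{-\alpha}}(4-(T-s)^{-\alpha/2})$.

The third case is that $\tilde H_\tau>L$. The bound in Lemma \ref{stability} is then at most $Cr^{-1}e^{\theta\tilde H_\tau}$. Together with (T1), this gives $|\tilde h^0|\le\tilde H_\tau-7L/8+C$ on $\cc$ at time $\tau$. By \eqref{split},
\[
|\tilde h^0(T,0)|\le\tilde H_\tau+|\tilde h^\tau(T,0)|-\frac{7L}8+\frac{d+3}q\log T+C.
\]
For each fixed value of $\tau$, the first two terms on the right are independent. Summing over the possible values of $\tau$ and using \eqref{Hbound} and (I), we see that this case contributes at most
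\[
CT\cdot T^{3(d+3)}r^{-7q/(8\theta)}\le1/T.
\]
Altogether, for large $T$,
\[
\ee e^{q_T|h^0(T,0)|}\le e^{CT^{-\alpha}}\bigl(4-\lceil T/2\rceil^{-\alpha/2}\bigr)+2/T\le4-T^{-\alpha/2}.
\]

{\it Proof of {\rm(II)}.} Apply Lemma \ref{insens} to $F=f^s$. By (T3), we may take $\omega=CT^{-\alpha}$, so that $\omega^4=C/r$. The variable $W=h^0(T,0)-h^s(T,0)$ is centered, and $\ee W^2\le C$ by (I). Lemma \ref{conc} with $\Delta=C/r$ now gives (II).

{\it Proof of {\rm(III)}.} Let $T/2\le m\le T$ and $\|\psi\|\le\omega\le\omega_0$. Apply Lemma \ref{insens} to $F=(f^0)^\psi$, with $\psi$ added at time $T-m$. For every close pair and every $|x|_1\le T/2$,
\begin{equation}\label{Nclose}
|\tilde N_{T,m}\psi(x)-N_{T,m}\psi(x)|\le C(r^{-1}+\omega^4).
\end{equation}
This holds for all such $\psi$ simultaneously. Taking $\omega=r^{-1/2}$ and using \eqref{quad}, we get
\begin{equation}\label{Gclose}
\|\tilde G_{T,m}(x,\cdot)-G_{T,m}(x,\cdot)\|_\tv\le Cr^{-1/2}=CT^{-2\alpha}.
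\end{equation}
For typical $z$, parts (d) and (c) of Proposition \ref{walk} bound the left sides of (G1) and (G2) by $Cm^{-2\eta}$ and $m^{-3\sigma/2}$. By \eqref{Gclose}, both conditions then hold with $K=1$ for any $\tilde z$ that belongs to a close pair. By \eqref{iso} and \eqref{Hbound}, such $\tilde z$ have probability at least $1-2T^{-2M}$.

Condition (G3) applies only if $T=2m$. Each entry in it is then a constant plus $G_{T,m}\psi(0)$ for a fixed $\psi$ with $\|\psi\|\le1$. Each entry has mean zero, by symmetry and the definition of $\beta_m$. So \eqref{Gclose} and Lemma \ref{conc} show that all entries are $O(T^{-2\alpha})$, except with probability $CT^{-2M}$. This proves (III).

For later use, note that \eqref{Nclose} and Lemma \ref{conc} also give, for $T=2m$ and each fixed $\psi$ with $\|\psi\|\le\omega\le\omega_0$,
\begin{equation}\label{Nconc}
\pp\bigl(|N_{2m,m}\psi(0)-\ee N_{2m,m}\psi(0)|>C(m^{-\alpha}+\omega^4)\bigr)\le m^{-M}.
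\end{equation}

{\it Proof of {\rm(IV)}.} Let $T=2n$. Parts (a) and (d) of Proposition \ref{walk}, together with \eqref{typ}, give
\begin{equation}\label{betas}
|\beta_n-\beta_m|\le Cn^{-\delta/5}\qquad\text{for }n^{1-\delta}\le m\le n^{1-\delta/2}.
\end{equation}
Take $m=\lceil n^{1-\delta}\rceil$. Since $Cn^{-\delta/5}\le m^{-\delta/10}-n^{-\delta/10}$ for large $n$, (IV) at time $2m$ implies (IV) at time $2n$.

The induction step works for all $T$ beyond a threshold $T_0$ that depends only on $d$ and $\phi$. Choosing $\lambda_0$ accordingly completes the proof of Proposition \ref{induction}. From now on $\lambda\le\lambda_0$, and all the estimates above are available for every large $T$.

\subsection{The stationary surface}
By \eqref{tele} and (I), $h^{t-n}(t,x)$ is Cauchy in $L^2$ as $n\to\infty$. Call its limit $\chi(t,x)$. This field is centered and stationary, and $\ee e^{|\chi(0,0)|}\le4$ by Fatou's lemma. Passing to the limit in \eqref{tele} gives
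\begin{equation}\label{chi}
\pp(|h^0(t,x)-\chi(t,x)|>Ct^{-\alpha})\le2t^{-M}.
\end{equation}

Let $c(n,k):=\mu(n+k)-\mu(n)$. By \eqref{center}, $|c(n',k)-c(n,k)|\le Cn^{-\alpha}$ whenever $n$ is large and $k\le n\le n'\le2n$. Summing over dyadic scales shows that $c(n,k)$ converges as $n\to\infty$, with error at most $Cn^{-\alpha}$ for $k\le n$. The limit is additive in $k$, so it equals $kv_*$ for some $v_*$. Summing over dyadic scales once more shows that $\mu(n)-nv_*$ converges to some $c_*$. Letting $s\to-\infty$ in the recursion for $f^s$ shows that $v_*t+\chi(t,x)$ solves \eqref{evolve}. Together with (I), this proves Theorem \ref{main}(a).

\subsection{Identification of the limit}
With $\ell_i(y):=\bar y\cdot e_i$ and the form $Q$ associated with $f^0$, define
\[
\gamma_m:=\frac1{2m}\ee Q_{2m,m,0}[\ell_1,\ell_1].
\]
By Lemma \ref{response}(ii), $|\gamma_m|\le\theta\beta_m$. By symmetry, $\ee Q_{2m,m,0}[\ell_i,\ell_j]=2m\gamma_m1_{\{i=j\}}$. Let $\Phi_m$ be given by \eqref{colehopf} with coefficients $(\beta_m,\gamma_m)$.

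\begin{prop}\label{macro}
Let $g$ be smooth, with bounded derivatives of orders one to four. Fix $t_*\ge1$, and let $T=\lceil t_*\ve^{-2}\rceil$ and $\ve^{-2+2\delta}\le m\le\ve^{-2+\delta}$. For small $\ve$, with probability at least $1-\ve$,
\[
\max_{(t,x)\in\cc}|f_\ve(t,x)-f^0(t,x)-\Phi_m(\ve^2t,\ve x)|\le C\ve^{\delta/3}.
\]
In this proposition and its proof, $C$ and the threshold for $\ve$ may also depend on $g$ and $t_*$.
\end{prop}
\begin{proof}
Differentiating \eqref{colehopf} shows that the spatial derivatives of $\Phi_m$ of orders one to four are bounded, uniformly in $m$ and in time. By the equation, so are its first two time derivatives. Put $\psi_t(y):=\Phi_m(\ve^2t,\ve y)$ and
\[
\psi_t^x(y):=(\psi_t(y)-\psi_t(x))1_{\{|y-x|\le R_m\}}.
\]
Then $\|\psi_t^x\|\le\omega:=C\ve R_m\le C\ve^{\delta/2-4\eta}$. Let $N$ denote the response of $f^0$, and suppose that $z$ is typical for the horizon $T$.

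We first remove the truncation. Let $(t,x)\in\cc$ and $k\le\min\{2m,t\}$. Apply \eqref{expo} to the surface $(f^0)^{\psi}$ with $\psi=\psi^x_{t-k}$. This gives
\begin{equation}\label{trunc}
\begin{aligned}
&|N_{t,k}\psi_{t-k}(x)-\psi_{t-k}(x)-N_{t,k}\psi^x_{t-k}(x)|\\
&\qquad\le\theta^{-1}\log E^\psi_{t,x}\exp\bigl(C\ve|Y_k|1_{\{|Y_k|>R_m\}}\bigr).
\end{aligned}
\end{equation}
Since $\ve m^{1/2+\eta}\to0$, the right side is negligible by Lemma \ref{response}(i) and Proposition \ref{walk}(a) with $n=2m$. In particular,
\begin{equation}\label{short}
|N_{t,t}\psi_0(x)-\psi_t(x)|\le C\omega\qquad\text{for }(t,x)\in\cc\text{ with }t<2m.
\end{equation}

Now let $t\ge2m$, and write $\psi=\psi_{t-m}$. Let $N'$ be the response of $f^{t-2m}$. By \eqref{tele} and \eqref{transfer}, $N_{t,m}\psi^x(x)$ is within $Cm^{-\alpha}$ of $N'_{t,m}\psi^x(x)$. By \eqref{Nconc}, the latter is within $C(m^{-\alpha}+\omega^4)$ of its mean. These two statements fail with probability at most $Cm^{d-M}$.

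To compute the mean, note that
\[
\psi^x(x+y)=\nabla\psi(x)\cdot\bar y+\tfrac12\nabla^2\psi(x)[\bar y,\bar y]+O(\omega^3),
\]
where the second term is $O(\omega^2)$. Lemma \ref{response}(ii) and symmetry give
\[
\ee N'_{t,m}\psi^x(x)=m\beta_m\Delta\psi(x)+m\gamma_m|\nabla\psi(x)|^2+O(\omega^3).
\]
By the equation for $\Phi_m$, the right side equals $\psi_t(x)-\psi_{t-m}(x)+O(\omega^3)$. Combine this with \eqref{trunc}, \eqref{typ} and a union bound over $\cc$. With probability at least $1-\ve$, we have both \eqref{short} and
\begin{equation}\label{block}
|N_{t,m}\psi_{t-m}(x)-\psi_t(x)|\le C(m^{-\alpha}+\omega^3)\quad\text{for }(t,x)\in\cc\text{ with }t\ge2m.
\end{equation}

The difference $D:=f_\ve-f^0$ satisfies $D(t,\cdot)=N_{t,k}[D(t-k,\cdot)]$ and $D(0,\cdot)=\psi_0$. Split $[0,t]$ into an initial piece of length less than $2m$, followed by blocks of length $m$ that end at times at least $2m$. By \eqref{maxp}, the errors in \eqref{short} and \eqref{block} add. Therefore, on $\cc$,
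\[
|D(t,x)-\psi_t(x)|\le C\omega+C\ve^{-2}m^{-1}(m^{-\alpha}+\omega^3)\le C\ve^{\delta/3}.\qedhere
\]
\end{proof}

\subsection{Completion of the proof}
We first show that the coefficients converge. Let $m$ be large and $m\le m'\le m^{1+\delta/2}$. Define $\ve$ by $\ve^{-2+2\delta}=m$. Then Proposition \ref{macro} applies to both $m$ and $m'$. Take $g(x)=x_1$, for which $\Phi_m(t,x)=x_1+\gamma_mt$. The two events supplied by the proposition intersect, and so $|\gamma_m-\gamma_{m'}|\le Cm^{-\delta/6}$. The same bound holds for $|\beta_m-\beta_{m'}|$, by \eqref{betas} with $n=[m^{1/(1-\delta)}]$. Summing along scales that increase by the power $1+\delta/2$, we obtain limits $\beta_*\ge\beta/2$ and $\gamma_*$ with
\begin{equation}\label{limits}
|\beta_m-\beta_*|+|\gamma_m-\gamma_*|\le Cm^{-\delta/6}.
\end{equation}

It follows from \eqref{colehopf} that $\Phi_m\to\Phi$ locally uniformly. So for $g$ as in Proposition \ref{macro},
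\[
f_\ve(t_\ve,x_\ve)-f^0(t_\ve,x_\ve)\to\Phi(t,x)
\]
in probability, uniformly on compact sets. Every Lipschitz function is a uniform limit of such functions, and both sides are contractions in $g$ for the supremum norm. So the convergence holds for all Lipschitz $g$. By \eqref{chi}, a union bound, and the convergence of $\mu(n)-nv_*$,
\[
f^0(t_\ve,x_\ve)-v_*t_\ve-c_*-\chi(t_\ve,x_\ve)\to0
\]
in probability, uniformly on compact subsets of $(0,\infty)\times\rr^d$. This proves Theorem \ref{main}(b).

For fixed $m$, the numbers $\beta_m$ and $\gamma_m$ are expectations of bounded continuous functions of finitely many variables $\zeta(z_{t,x})$. As $\lambda\to0$, they converge to their values at $\lambda=0$, uniformly in $\zeta$. The constant in \eqref{limits} does not depend on $\zeta$, so the same is true of $\beta_*$ and $\gamma_*$. At $\lambda=0$, we have already seen that $\beta_m\to\beta$. Also, for $\lambda=0$ and $g(x)=x_1$,
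\[
f_\ve(t,x)=\ve x_1+t\,\phi((\ve a\cdot e_1)_{a\in A})=\ve x_1+t(\gamma\ve^2+O(\ve^3)),
\]
which shows that $\gamma_*=\gamma$. This proves Theorem \ref{main}(c).

Finally, $\chi(t,x)$ is approximated in $L^2$, uniformly in $(t,x)$, by $h^{t-n}(t,x)$. These variables are centered, and they are independent at sites more than $2n$ apart in the $\ell^1$ norm. Hence the averages of $\chi(t,\cdot)$ over balls of growing radius tend to zero in $L^2$. Corollary \ref{avg} now follows from Theorem \ref{main}(b) and the continuity of $\Phi$.

\begin{thebibliography}{99}
\bibitem{ac} A.~Adhikari and S.~Chatterjee. An invariance principle for the 1D KPZ equation. arXiv:2208.02492.
\bibitem{bs} G.~Barles and P.~E.~Souganidis. Convergence of approximation schemes for fully nonlinear second order equations. {\it Asymptotic Anal.} 4 (1991), 271--283.
\bibitem{bol} E.~Bolthausen. A note on the diffusion of directed polymers in a random environment. {\it Comm. Math. Phys.} 123 (1989), 529--534.
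\bibitem{bk} J.~Bricmont and A.~Kupiainen. Random walks in asymmetric random environments. {\it Comm. Math. Phys.} 142 (1991), 345--420.
\bibitem{cgt} G.~Cannizzaro, M.~Gubinelli and F.~Toninelli. Gaussian fluctuations for the stochastic Burgers equation in dimension $d\ge2$. {\it Comm. Math. Phys.} 405 (2024).
\bibitem{ckm} G.~Cannizzaro, T.~Klose and Q.~Moulard. Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension. arXiv:2601.05945.
\bibitem{ch} P.~Carmona and Y.~Hu. On the partition function of a directed polymer in a Gaussian random environment. {\it Probab. Theory Related Fields} 124 (2002), 431--457.
\bibitem{cha} S.~Chatterjee. Universality of deterministic KPZ. arXiv:2102.13131.
\bibitem{super} S.~Chatterjee. Superconcentration in surface growth. arXiv:2103.09199.
\bibitem{poly} S.~Chatterjee. Weak convergence of directed polymers to deterministic KPZ at high temperature. arXiv:2105.05933.
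\bibitem{local} S.~Chatterjee. Local KPZ behavior under arbitrary scaling limits. arXiv:2110.01062.
\bibitem{cs} S.~Chatterjee and P.~E.~Souganidis. Convergence of deterministic growth models. arXiv:2108.00538.
\bibitem{ccm} F.~Comets, C.~Cosco and C.~Mukherjee. Renormalizing the Kardar--Parisi--Zhang equation in $d\ge3$ in weak disorder. arXiv:1902.04104.
\bibitem{dgrz} A.~Dunlap, Y.~Gu, L.~Ryzhik and O.~Zeitouni. Fluctuations of the solutions to the KPZ equation in dimensions three and higher. {\it Probab. Theory Related Fields} 176 (2020), 1217--1258.
\bibitem{is} J.~Z.~Imbrie and T.~Spencer. Diffusion of directed polymers in a random environment. {\it J. Stat. Phys.} 52 (1988), 609--626.
\bibitem{kpz} M.~Kardar, G.~Parisi and Y.-C.~Zhang. Dynamic scaling of growing interfaces. {\it Phys. Rev. Lett.} 56 (1986), 889--892.
\bibitem{kaz} N.~Kazamaki. {\it Continuous Exponential Martingales and BMO.} Lecture Notes in Math. 1579, Springer, 1994.
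\bibitem{ll} G.~F.~Lawler and V.~Limic. {\it Random Walk: A Modern Introduction.} Cambridge University Press, 2010.
\bibitem{llwz} D.-Z.~Liu, F.~Luo, T.~Wu and Y.~Zong. Subcritical limits of a 1D KPZ growth surface with finite moments. arXiv:2609.08308.
\bibitem{lz} D.~Lygkonis and N.~Zygouras. Edwards--Wilkinson fluctuations for the directed polymer in the full $L^2$-regime for dimensions $d\ge3$. {\it Ann. Inst. Henri Poincar\'e Probab. Stat.} 58 (2022).
\bibitem{mu} J.~Magnen and J.~Unterberger. The scaling limit of the KPZ equation in space dimension 3 and higher. arXiv:1702.03122.
\bibitem{maurey} B.~Maurey. Some deviation inequalities. {\it Geom. Funct. Anal.} 1 (1991), 188--197.
\bibitem{sz} A.-S.~Sznitman and O.~Zeitouni. An invariance principle for isotropic diffusions in random environment. {\it Invent. Math.} 164 (2006), 455--567.
\bibitem{ton} F.~L.~Toninelli. $(2+1)$-dimensional interface dynamics: mixing time, hydrodynamic limit and anisotropic KPZ growth. arXiv:1711.05571.
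\bibitem{unt} J.~Unterberger. Generalized PDE estimates for KPZ equations through Hamilton--Jacobi--Bellman formalism. arXiv:1312.5293.
\end{thebibliography}

\end{document}
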